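\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Examples}[Theorem]{Examples}
\numberwithin{equation}{section}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title{Rapid decay of graphical small cancellation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a graphical $Gr'(\frac16)$ small cancellation group over a finite alphabet has the rapid decay property if and only if the automorphism groups of the components of its defining graph have it uniformly. The pieces may be unbounded, and the group need not be relatively hyperbolic. In particular all classical and graphical $C'(\frac16)$ groups, including those containing expanders, have rapid decay with one universal polynomial. We deduce the Baum--Connes conjecture for every graphical $C'(\frac16)$ group.
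\end{abstract}

\maketitle

\section{Introduction}

The rapid decay property originates in Haagerup's work on free groups \cite{Haa} and was isolated by Jolissaint \cite{Jol}. It holds for hyperbolic groups \cite{dlH}, and it is the analytic input in Lafforgue's approach to the Baum--Connes conjecture \cite{Laf02}.

\begin{Definition}[rapid decay]
Let $P$ be a polynomial with nonnegative coefficients and $P(1)\ge1$. A group with a length function has \emph{RD with polynomial $P$} if
\[\|f*g\|_2\le P(r)\|f\|_2\|g\|_2\]
for all $r\ge1$ and all finitely supported functions $f,g$ such that $f$ is supported on elements of length at most $r$. A finitely generated group \emph{has RD} if this holds for a word length and some $P$.
\end{Definition}

For relatively hyperbolic groups, the property is decided by the peripheral subgroups.

\begin{Theorem}[Dru\c{t}u--Sapir \cite{DS}]\label{thm:DS}
A finitely generated group which is hyperbolic relative to $H_1,\dots,H_m$ has RD if and only if every $H_i$ has RD.
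\end{Theorem}

Our aim is the corresponding statement for graphical small cancellation groups, which go back to Gromov \cite{Gro}. A graph $\Gamma$ labelled by a finite set $S$ defines a group $G(\Gamma)$, with generators $S$ and with the labels of the simple cycles of $\Gamma$ as relators. The $Gr'(\frac16)$ condition says that the \emph{pieces}, the paths which can be read at two essentially different places of $\Gamma$, are short compared with the cycles containing them. It guarantees that the components of $\Gamma$ embed isometrically in the Cayley graph. In this way Osajda \cite{Osa} obtained groups which contain expanders isometrically. Groups containing expanders, known as monsters, are not exact and provide counterexamples to the Baum--Connes conjecture with coefficients \cite{HLS}.

The embedded components resemble peripheral cosets \cite{GS,ACGH}. Han \cite{Han} determined when this can be taken literally: the Cayley graph is asymptotically tree-graded with respect to them exactly when the pieces have bounded length. In that case $G(\Gamma)$ is hyperbolic relative to the automorphism groups of the components, and Theorem \ref{thm:DS} applies. But $\Gamma$ then has only finitely many components up to isomorphism, which excludes Osajda's groups and all infinitely presented classical small cancellation groups. In general $G(\Gamma)$ need not be hyperbolic relative to any family of proper subgroups \cite{GS}.

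We show that the conclusion of Theorem \ref{thm:DS} survives with no condition on the pieces. Say that the automorphism groups of the components have \emph{uniform RD} if there is one polynomial $P$ with the following property. For every component $\Gamma_0$ and every vertex $y$ of $\Gamma_0$, the group $\Aut(\Gamma_0)$ of label-preserving automorphisms, with the length $h\mapsto d(y,hy)$, has RD with polynomial $P$.

\begin{Theorem}\label{thm:main}
Let $\Gamma$ be a $Gr'(\frac16)$-labelled graph over a finite set $S$. Then $G(\Gamma)$ has RD if and only if the automorphism groups of the components of $\Gamma$ have uniform RD. If they have it with polynomial $P$, then $G(\Gamma)$, with the word length of $S$, has RD with a polynomial depending only on $P$.
\end{Theorem}

We call $G(\Gamma)$ a \emph{graphical $C'(\frac16)$ group} if in addition the automorphism groups of all components are trivial.

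\begin{Corollary}\label{cor:universal}
There is a single polynomial with which every classical or graphical $C'(\frac16)$ group over a finite alphabet has RD.
\end{Corollary}

\begin{Corollary}\label{cor:BC}
Let $\Gamma$ be as in Theorem \ref{thm:main}. If the automorphism groups of its components are finite and have uniform RD, then $G(\Gamma)$ satisfies the Baum--Connes conjecture without coefficients. In particular every graphical $C'(\frac16)$ group does, and its reduced $C^*$-algebra has no idempotents other than $0$ and $1$.
\end{Corollary}

Arzhantseva and Dru\c{t}u treat RD for classical $C'(\frac1{10})$ groups in the preprint \cite{AD}. They ask whether it holds for all $C'(\frac16)$ groups and for monsters \cite[Question 1.2]{AD}, and they suggest this as a route to the Baum--Connes conjecture for monsters. The closest result to ours is due to Alekseev and Finn-Sell \cite[Theorem B.1]{AFS}. They prove RD for a refined graphical construction, under additional hypotheses, by an estimate which uses the number of vertices in the overlaps of components. Under the $Gr'(\frac16)$ condition alone these overlaps can be trees of exponential growth, and this is the main difficulty below. The Baum--Connes conjecture for sufficiently lacunary monsters is approached through controlled $K$-theory in \cite{FS}; see also \cite{AFS}. Corollary \ref{cor:BC} needs no lacunarity and no special labelling. For general groups, counterexamples to the conjecture have recently been announced \cite{OAI}. Our results do not cover Gromov's original random labellings, which do not satisfy $Gr'(\frac16)$.

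\vspace{.5em}
\noindent\textbf{Outline of the proof.}
Rapid decay amounts to a polynomial bound for the norm $\tau(r)$ of a trilinear form, summed over the triangles of diameter at most $r$. The usual method \cite{RRS,Laf00,CR,DS,Sap} finds a centre of each triangle which every side determines up to polynomially many choices. It breaks down when three components meet at a vertex deep inside their pairwise overlaps.

We first approximate $\Gamma$ by graphs with finitely many orbits of vertices. For these we bound $\tau$ by a polynomial which depends on the graph. The main step removes this dependence. The Cauchy--Schwarz inequality replaces a triangle by a polygon glued from boundedly many triangles. Small cancellation and Ramsey's theorem then allow us to triangulate the polygon again, so that one triangle is of a simpler kind. The other triangles are estimated by $\tau$ itself. The outcome is an inequality
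\[\tau(r)\le Cr^C\,\tau(Cr)^{1-\varepsilon}\]
in which $C$ and $\varepsilon>0$ depend only on $P$. Iterating it turns any polynomial bound into a uniform one, and a uniform bound passes to the limit.

\vspace{.5em}
\noindent\textbf{The structure of this paper.}
Section \ref{sec:prelim} recalls what we need from graphical small cancellation theory. Section \ref{sec:proof} proves the theorem and its corollaries, and ends with examples.

\section{Preliminaries}\label{sec:prelim}

Paths are edge paths, and $\overline p$ is the inverse of $p$. A path is \emph{reduced} if it does not backtrack. Every path in a graph is homotopic, relative to its endpoints, to a unique reduced path, its \emph{reduced form}.

\subsection{Graphical small cancellation}

Let $\Gamma$ be a directed graph with edges labelled by a finite set $S$, such that two edges with the same label have distinct initial vertices and distinct terminal vertices. Automorphisms always preserve labels. A \emph{piece} is a reduced labelled path with two label-preserving maps to $\Gamma$ which do not differ by an automorphism of $\Gamma$. We also count paths of length zero as pieces. Subpaths and inverses of pieces are pieces. The graph is \emph{$Gr'(\frac16)$-labelled} if $|p|<\frac16|O|$ whenever a piece $p$ is a subpath of a simple cycle $O$ of $\Gamma$.

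Assume this condition. Put $G=G(\Gamma)$, and let $X$ be its Cayley graph over $S$. We regard $X$ as a graph, so its universal cover $\widetilde X$ is a tree. For each ordered pair of vertices we fix a geodesic $[x,y]$, in such a way that $g[x,y]=[gx,gy]$.

\begin{Lemma}[{\cite[Lemma 2.15]{GS}}]
Let $y$ be a vertex of a component $\Gamma_0$ of $\Gamma$, and let $x$ be a vertex of $X$. Exactly one label-preserving map $\Gamma_0\to X$ sends $y$ to $x$. It is an isometric embedding with convex image.
\end{Lemma}

The stabilizer of the image is identified with $\Aut(\Gamma_0)$ \cite[Lemma 2.6]{Han}. Let $\cA$ consist of all these images, together with all single vertices of $X$. We call the members of $\cA$ the \emph{components of $X$}, or just components.

A path in $X$ is a piece if its label is that of a piece. A reduced path lying in two distinct components is a piece \cite[Lemma 2.5]{Han}. A geodesic occupies at most half of any cycle containing it, so we have:
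\begin{equation}\label{eq:star}
\parbox{0.82\textwidth}{\emph{no simple cycle in a component is a concatenation of six pieces, or of a geodesic and three pieces.}}
\end{equation}
In particular pieces are simple paths, and two distinct components which meet intersect in a tree.

\subsection{Diagrams and geodesic triangles}

A diagram is a finite contractible planar $2$-complex whose $1$-skeleton is mapped combinatorially to $X$. We call it \emph{reduced} if the boundary of each face $\Pi$ is mapped isomorphically to a simple cycle in a component $A(\Pi)$, and faces which share an edge have distinct components. A path common to two faces is then a piece.

\begin{Lemma}[{\cite[Lemma 2.13 and its proof]{Gru}, \cite[Theorem 1.23]{GruT}}]
Every closed path in $X$ bounds a reduced diagram.
\end{Lemma}

Suppose that a reduced diagram is a disc with at least two faces. An \emph{arc} is a maximal path whose inner vertices have valence two. Let $e(\Pi)$ and $i(\Pi)$ count the exterior and interior arcs of a face. Euler's formula gives $\sum_\Pi(6-2e(\Pi)-i(\Pi))\ge6$. If $e(\Pi)=0$ then $i(\Pi)\ge7$, and if $e(\Pi)\ge2$ then $i(\Pi)\ge2$. Calling $\Pi$ a \emph{shell} if $e(\Pi)=1$ and $i(\Pi)\le3$, we obtain Greendlinger's inequality
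\begin{equation}\label{eq:shell}
\sum_{\Pi\text{ a shell}}(4-i(\Pi))\ge6 .
\end{equation}
In particular there are at least two shells.

By \eqref{eq:star}, Strebel's classification applies to reduced diagrams of geodesic triangles. We state it in words; the forms are drawn in \cite[Figure 2.2.1]{Han}. Here $\{i,j,k\}=\{1,2,3\}$, and a path made of interior arcs is named by the endpoints of these arcs.

\begin{Theorem}[{Strebel \cite[Theorem 43]{Str}}]\label{thm:Strebel}
Let $D$ be a reduced diagram bounded by a simple geodesic triangle with vertices $z_i$ and sides $\gamma_{ij}=\gamma_{ji}$. Then $D$ consists of a core and three possibly empty ladders. The $i$-th ladder is a row of faces starting at $z_i$, each bounded by a subpath of $\gamma_{ij}$, a subpath of $\gamma_{ik}$ and at most two interior arcs. It is attached to the core along an arc $q_i$ joining these two sides. If it is empty, we put $q_i=z_i$. The core is one of the following.
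\begin{itemize}
\item Forms $\mathrm I$--$\mathrm{III}$: a single face, whose boundary contains $q_1,q_2,q_3$.
\item Form $\mathrm{IV}$: six faces $\Pi_i$ and $\Pi_{ij}=\Pi_{ji}$. There are interior vertices $m,n_1,n_2,n_3$ and vertices $u_{ij},u_{ji}\in\gamma_{ij}$. The face $\Pi_i$ is bounded by $q_i$, subpaths $\sigma_{ij}\subset\gamma_{ij}$ and $\sigma_{ik}\subset\gamma_{ik}$, and $u_{ij}n_iu_{ik}$. The face $\Pi_{ij}$ is bounded by a subpath of $\gamma_{ij}$ and $u_{ij}n_imn_ju_{ji}$.
\item Form $\mathrm V$: three faces $\Pi_i$. There are an interior vertex $m$ and vertices $t_{ij}=t_{ji}\in\gamma_{ij}$. The face $\Pi_i$ is bounded by $q_i$, subpaths $\sigma_{ij}\subset\gamma_{ij}$ and $\sigma_{ik}\subset\gamma_{ik}$, and $t_{ij}mt_{ik}$.
\end{itemize}
\end{Theorem}

\section{The proof of the Theorem}\label{sec:proof}

Until Section \ref{sec:end} we assume that $\Gamma$ is $Gr'(\frac16)$-labelled, that the automorphism groups of its components have uniform RD with polynomial $P$, and that $\Aut(\Gamma)$ has finitely many orbits of vertices. By the last assumption, there is $\nu<\infty$ such that each vertex of $X$ lies in at most $\nu$ components.

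\subsection{Intersections of embedded components}

Case (i) of the next lemma and the Helly property below are versions of results of Osajda and Prytu{\l}a \cite{OP}, who build on work of Wise.

\begin{Lemma}\label{lem:cycle}
Let $p_1\cdots p_n$ be a closed path in $X$. Assume one of the following:
\begin{itemize}
\item[(i)] $n\le6$, and each $p_j$ either is a piece or lies in a specified component $C_j$;
\item[(ii)] $n\le4$, the path $p_n$ is a geodesic, and the other $p_j$ are as in (i).
\end{itemize}
Then each $p_j$ with a specified component can be replaced by a path in $C_j$ with the same endpoints, so that the new closed path lifts to a closed path in $\widetilde X$.
\end{Lemma}

\begin{proof}
Choose the replacements and a reduced diagram $D$ with as few faces as possible. No face $\Pi$ with $A(\Pi)=C_j$ has an edge on $p_j$, since otherwise we could push $p_j$ across it. Suppose that $D$ has a face, and let $D_0$ be a maximal disc in $D$. Its boundary is divided by at most $n$ vertices, called corners, into segments, each formed by the edges coming from one $p_j$. A path common to a face and a segment is a piece, except that in case (ii) it is a geodesic when $j=n$.

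By \eqref{eq:star}, $D_0$ is not a single face. For a shell $\Pi$ of $D_0$, let $c(\Pi)$ be the number of corners inside its exterior arc. Then $c(\Pi)\ge1$ by \eqref{eq:star}. As there are at least two shells, none contains all the corners. Hence the $c(\Pi)+1$ parts of the exterior arc lie in distinct segments. Now \eqref{eq:star} gives $4-i(\Pi)\le c(\Pi)-2$ in case (i), and $4-i(\Pi)\le c(\Pi)$ in case (ii). The sum in \eqref{eq:shell} is therefore at most $2$ or $4$ respectively, a contradiction. So $D$ is a tree.
\end{proof}

Let $B,C$ be disjoint components. By convexity, a geodesic from $B$ to $C$ meets them in an initial and a terminal segment. We call the subpath between these segments its \emph{gap}. A \emph{bridge} between $B$ and $C$ is a reduced path from $B$ to $C$ which is a concatenation of two pieces and has no inner vertex in $B\cup C$.

\begin{Corollary}\label{cor:geometry}\leavevmode
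\begin{itemize}
\item[(a)] The reduced form of a concatenation of three pieces is the only geodesic between its endpoints.
\item[(b)] Let $\gamma$ be a geodesic from a component $B$ to a component $C$. If $B$ meets $C$, then $\gamma$ lies in $B\cup C$, and so meets $B\cap C$. Otherwise, the gap of $\gamma$ lies in every component and in every piece which meets both $B$ and $C$.
\item[(c)] Finitely many pairwise intersecting components have a common vertex.
\item[(d)] There is at most one bridge between two components $B,C$. Suppose that $pp'$ is a reduced path from $B$ to $C$, where $p,p'$ are pieces whose common endpoint $w$ is not in $B\cup C$. Then $B$ and $C$ are disjoint, and their bridge is a subpath of $pp'$ containing $w$.
\end{itemize}
\end{Corollary}

\begin{proof}
Part (a) is a case of Lemma \ref{lem:cycle}(ii). If a component or piece $Z$ meets $B$ and $C$, the same lemma shows that $\gamma\subset B\cup Z\cup C$. This gives (b), where $Z$ is a vertex of $B\cap C$ in the first case.

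For three components, (c) follows from Lemma \ref{lem:cycle}(i), because the sides of a triangle in a tree have a common vertex. Given distinct $B_1,\dots,B_k$ with $k\ge4$, choose by induction $w_i\in\bigcap_{j\ne i}B_j$ for $i=1,2,3$. The geodesic $[w_i,w_j]$ lies in all the components other than $B_i,B_j$, so it is a piece. By the lemma these three geodesics have a common vertex, and it lies in all $k$ components.

Two bridges, joined by a path in $B$ and a path in $C$, form a closed path as in Lemma \ref{lem:cycle}(i). After lifting, both are the shortest path between the same two disjoint subtrees, so they coincide. Finally, $pp'$ is a geodesic by (a). So $B\cap C=\emptyset$ by (b), and the gap of $pp'$ is a bridge containing $w$.
\end{proof}

\begin{Lemma}\label{lem:face}
Let $\sigma qpp'q'$ be a simple cycle in a component $A$, where $\sigma$ is a geodesic, $p,p'$ are pieces, and $q,q'$ lie in components $B,C\ne A$ respectively. Then $qpp'q'$ consists of a piece in $B$, the bridge between $B$ and $C$, and a piece in $C$.
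\end{Lemma}

\begin{proof}
The paths $q,q'$ are pieces. If the common endpoint of $p$ and $p'$ were in $B$, then $qp\subset A\cap B$ would be a piece, contrary to \eqref{eq:star}. Likewise it is not in $C$. Now apply Corollary \ref{cor:geometry}(d).
\end{proof}

\subsection{Norms of sets of polygons}

A \emph{flag} is a pair $(y,B)$, where $B\in\cA$ and $y$ is a vertex of $B$, called the base point. The group $G$ acts freely on the set $V$ of flags, with finitely many orbits. An \emph{$n$-gon} is an element of $V^n$, read cyclically, and its diameter is that of its set of base points. A \emph{kernel} is a $G$-invariant function $f\colon V^2\to[0,\infty)$, and $\|f\|$ denotes its $\ell^2$-norm on $G\backslash V^2$. For a $G$-invariant set $\cQ$ of $n$-gons of bounded diameter, put
\[\|\cQ\|=\sup_{\|f_i\|\le1}\ \sum_{G\backslash\cQ}f_1(v_1,v_2)f_2(v_2,v_3)\cdots f_n(v_n,v_1).\]
This is finite, monotone and subadditive in $\cQ$. For triangles it is unchanged by permuting the three vertices. Let $\tau(r)\ge1$ be the norm of the set of all triangles of diameter at most $r$.

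If we sum $f_1\cdots f_{n-1}$ over those $v_2,\dots,v_{n-1}$ for which $(v_1,\dots,v_n)\in\cQ$, we get a kernel in $(v_1,v_n)$. By duality its norm is at most $\|\cQ\|$. Consequently, if a fixed diagonal cuts each polygon of $\cQ$ into a polygon of $\cQ'$ and a polygon of $\cQ''$, then
\begin{equation}\label{eq:glue}
\|\cQ\|\le\|\cQ'\|\,\|\cQ''\|.
\end{equation}
In particular the $n$-gons of diameter at most $r$ have norm at most $\tau(r)^{n-2}$. We also use the Hilbert--Schmidt inequality for nonnegative matrices:
\begin{equation}\label{eq:HS}
\sum_{i,j,k}a_{ij}b_{jk}c_{ki}\le\|a\|_2\|b\|_2\|c\|_2 .
\end{equation}

Consider the following sets of triples of components, each closed under permutations:
\begin{itemize}
\item[$\cC_0$:] the triples $(A,A,A)$;
\item[$\cC_1$:] the triples consisting of a component and two of its vertices;
\item[$\cC_2$:] the triples in which one member meets the other two;
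\item[$\cC_3$:] the triples whose members all meet some one component.
\end{itemize}
Thus $\cC_0\cup\cC_1\subset\cC_2\subset\cC_3$. For each of these sets $\cC$, let $\cC(r)$ be the set of triangles of diameter at most $r$ whose components form a triple in $\cC$. The next lemma is the only place where $P$ is used.

\begin{Lemma}\label{lem:C0}
$\|\cC_0(r)\|\le P(2r)$.
\end{Lemma}

\begin{proof}
Let $A$ be a component with stabilizer $H$, and write $x$ for the flag $(x,A)$. We may assume that $f_1(x,y)=0$ when $d(x,y)>r$. For $H$-orbits $O,O'$ of vertices of $A$, let $F_i(O,O')$ be the $\ell^2$-norm of $f_i$ on $H\backslash(O\times O')$. Take orbits $O,O',O''$ with $F_1(O,O')\ne0$, and representatives $x,y,z$ with $d(x,y)\le r$. The contribution of these orbits to the sum is
\[\sum_{h,h'\in H}f_1(x,hy)\,f_2(y,h^{-1}h'z)\,f_3(h'z,x).\]
The first factor vanishes unless $d(y,hy)\le2r$. So the contribution is at most $P(2r)F_1(O,O')F_2(O',O'')F_3(O'',O)$. Sum over the orbits, and over $A$ modulo $G$, and apply \eqref{eq:HS}.
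\end{proof}

Let $\cT$ be an invariant set of triangles of bounded diameter. An \emph{$n$-fan} of $\cT$ is a polygon $(o,v_0,\dots,v_n)$ such that $(o,v_i,v_j)\in\cT$ whenever $i$ is even and $|i-j|=1$. Thus a $1$-fan is a triangle of $\cT$, and a $2$-fan consists of two triangles with a common side. By permuting the vertices of the triangles we can choose which side this is.

\begin{Lemma}\label{lem:fan}
If $n$ is even or $n=1$, the set of $n$-fans of $\cT$ has norm at least $\|\cT\|^n$.
\end{Lemma}

\begin{proof}
Let $n$ be even. For a kernel $h$ of norm one, define an operator on $\ell^2(G\backslash V^2)$ by
\[(Mf)(o,v)=\sum_{u:\,(o,u,v)\in\cT}f(o,u)h(u,v).\]
Then $\|\cT\|=\sup_h\|M\|$. Since $M$ has nonnegative entries, $\|M\|^n$ is the supremum of $\langle(M^*M)^{n/2}f,g\rangle$ over kernels $f,g$ of norm one. When expanded, this is a sum over $n$-fans, in which the sides carry $f$, then $h$ and its transpose alternately, and finally the transpose of $g$.
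\end{proof}

A \emph{chain} is a finite sequence of flags. Three vertices of a polygon cut it into three chains, each of which includes its two ends. For a triangle the chains are the sides.

\begin{Definition}[reduction]
Fix $n\ge3$ and $R\ge1$. A \emph{rule of size $k$} assigns, $G$-equivariantly, a set of at most $k$ components to each chain with at most $n$ flags and diameter at most $R$. An $n$-gon \emph{reduces to $\cC$} under this rule if it can be cut at three vertices $u_1,u_2,u_3$ so that the following holds for some $(C_1,C_2,C_3)\in\cC$. Each $C_i$ is assigned to both chains ending at $u_i$, and comes within distance $R$ of the base point of $u_i$.
\end{Definition}

For triangles, the next lemma is the standard argument of \cite{RRS,Laf00,CR,DS}. For longer polygons, the point is that the rule may use all the flags of a chain.

\begin{Lemma}\label{lem:reduce}
Let $\cQ$ be an invariant set of $n$-gons of diameter at most $R$, all of which reduce to $\cC$ under a rule of size $k$. Then
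\[\|\cQ\|\le n^3k^6\,\|\cC(3R)\|\,\tau(R)^{n-3}.\]
\end{Lemma}

\begin{proof}
At the cost of a factor $n^3$, fix the positions of the three cuts. Let the chains have $l_1,l_2,l_3$ sides, so that $l_1+l_2+l_3=n$. Fix kernels of norm at most one on the sides. Let $g_1(u_1,u_2)$ be the product of the kernels of the first chain, summed over all chains with $l_1$ sides and diameter at most $R$ from $u_1$ to $u_2$. Then $\|g_1\|\le\tau(R)^{l_1-1}$.

Let $F_1(u_1,C_1;u_2,C_2)$ be the same sum, restricted to the chains to which $C_1$ and $C_2$ are assigned. Then $\sum_{C_1,C_2}F_1\le k^2g_1$, so the $\ell^2$-norm of $F_1$ modulo $G$ is at most $k^2\|g_1\|$.

For each pair $(u,C)\in V\times\cA$ choose, equivariantly, a vertex $y\in C$ nearest to the base point of $u$. We say that $(u,C)$ lies over the flag $(y,C)$. Let $\phi_1(w_1,w_2)$ be the $\ell^2$-norm of $F_1$ on the pairs lying over $w_1$ and $w_2$. As $G$ acts freely on flags, $\|\phi_1\|\le k^2\tau(R)^{l_1-1}$. Define $F_2,F_3,\phi_2,\phi_3$ in the same way.

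The sum over $G\backslash\cQ$ is at most the sum of $F_1F_2F_3$ over all $(w_1,w_2,w_3)\in G\backslash\cC(3R)$ and all $(u_i,C_i)$ lying over $w_i$. By \eqref{eq:HS}, the inner sum is at most $\phi_1(w_1,w_2)\phi_2(w_2,w_3)\phi_3(w_3,w_1)$. The lemma follows.
\end{proof}

We now define the rule to be used. Given a finite set $Y\subset\cA$, form $Y^+$ by adding:
\begin{itemize}
\item for all vertices $y,z\in Y$ with $d(y,z)\le R$, the vertices of $[y,z]$, and every component containing a subpath of $[y,z]$ which is not a piece;
\item the vertices of every bridge of length at most $R$ between two members of $Y$.
\end{itemize}
A reduced path which is not a piece lies in at most one component, and bridges are unique. Hence $|Y^+|\le10|Y|^2R^2$. Start with the base points and components of the flags of a chain, and apply this operation five times. We say that the chain \emph{determines} the members of the resulting set. This is the \emph{standard rule}. Its size is bounded by a polynomial in $n$ and $R$ which does not depend on $\Gamma$.

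When we study triangles of diameter at most $r$, or their fans, we take $R=100r$. The paths used below will be geodesics between vertices already found, or will lie on faces of perimeter at most $9r$. They all satisfy the restrictions involving $R$.

\subsection{A bound which depends on the graph}\label{sec:apriori}

We first set up notation for a triangle of diameter at most $r$ with base points $x_1,x_2,x_3$. Let $\gamma_{12},\gamma_{23},\gamma_{31}$ be the geodesics $[x_1,x_2],[x_2,x_3],[x_3,x_1]$. Choose vertices $z_i\in\gamma_{ij}\cap\gamma_{ik}$ so that the sum of their mutual distances is minimal. Either the three geodesics have a common vertex, or their subpaths between the $z_i$ form a simple triangle. In the second case we fill it with a reduced diagram and use the notation of Theorem \ref{thm:Strebel}. Each face has at most four interior arcs, so its perimeter is at most $9r$.

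Put $A_i=A(\Pi_i)$ and $A_{ij}=A(\Pi_{ij})$. Let $B_i$ be the component of the face of the $i$-th ladder which contains $q_i$, or the vertex $z_i$ if that ladder is empty. By \eqref{eq:star}, neither of the two geodesic subpaths bounding a ladder face is a piece. Thus \emph{both sides at $x_i$ determine $B_i$}.

\begin{Proposition}\label{prop:apriori}
The function $\tau$ is bounded by a polynomial, which may depend on $\Gamma$.
\end{Proposition}

\begin{proof}
In this proof only, we enlarge the standard rule. Before the five operations, we add all components which meet a geodesic $[y,z]$ between two base points of the chain. For triangles, the size of the new rule is polynomial in $\nu R$.

If the three geodesics have a common vertex, the triangle reduces to $\cC_0$. The same holds if the core is a single face, since that face meets all three geodesics. In form IV, the side $ij$ is assigned $A_i$ and $A_j$, and hence $m$, by Lemma \ref{lem:face} applied to $\Pi_{ij}$. Again the triangle reduces to $\cC_0$. In form V we use the triple $(A_1,A_2,A_3)$. Lemma \ref{lem:reduce} holds, with the same proof, for any invariant set of triples. So by Lemma \ref{lem:C0} it remains to bound the norm of the set $\cT$ of triangles $(v_1,v_2,v_3)$ of diameter at most $r$ whose components $A_1,A_2,A_3$ are distinct and have a common vertex.

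Fix $(v_1,v_2)$, and choose a root in the tree $T=A_1\cap A_2$. Order the components $C$ which meet $T$ by the distance from the root to $C\cap T$. If $C\cap T$ meets an earlier subtree, then that subtree contains the vertex of $C\cap T$ nearest to the root. So we can colour these components greedily with $\nu$ colours, in such a way that two of the same colour do not meet in $T$. By Corollary \ref{cor:geometry}(c) they do not meet at all. We make this choice equivariantly in $(v_1,v_2)$, and split $\cT$ into $\nu$ classes according to the colour of $A_3$.

Let $(v_1,v_2,v_3)$ and $(v_1,v_2,v_3^*)$ lie in the same class. Cut the $2$-fan $(v_1,v_3,v_2,v_3^*)$ into the triangles $(v_3,v_i,v_3^*)$, $i=1,2$. If $A_3=A_3^*$, this component is assigned to every side of both triangles. Otherwise $A_3\cap A_3^*=\emptyset$, and by Corollary \ref{cor:geometry}(b) the component $A_i$ is assigned to every side of $(v_3,v_i,v_3^*)$. So both triangles reduce to $\cC_0$. Now \eqref{eq:glue} and Lemmas \ref{lem:C0}, \ref{lem:fan} and \ref{lem:reduce} bound the norm of each class by a polynomial.
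\end{proof}

\subsection{Triples of components near a common component}

From now on we use the standard rule, and no constant depends on $\nu$. Suppose that for each $r\ge1$ we are given an invariant set $\cT(r)$ of triangles of diameter at most $r$. We call this family \emph{small} if
\[\|\cT(r)\|\le Cr^C\,\tau(Cr)^{1-\varepsilon}\qquad(r\ge1),\]
where $C\ge1$ and $\varepsilon\in(0,1]$ depend only on $P$. We call $\cC_j$ small if the family $\cC_j(r)$ is. A union of boundedly many small families is small, and $\cC_0$ is small by Lemma \ref{lem:C0}.

\begin{Lemma}\label{lem:small}
Let $n$ be an absolute constant which is even or equal to $1$. If $\cC$ is small and every $n$-fan of $\cT(r)$ reduces to $\cC$, then the family $\cT(r)$ is small.
\end{Lemma}

\begin{proof}
By Lemmas \ref{lem:fan} and \ref{lem:reduce}, $\|\cT(r)\|^n$ is at most a universal polynomial in $r$ times $\|\cC(300r)\|\,\tau(100r)^{n-1}$. This is at most $C'r^{C'}\tau(C'r)^{n-\varepsilon}$. Take $n$-th roots.
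\end{proof}

\begin{Lemma}\label{lem:C1}
$\cC_1$ is small.
\end{Lemma}

\begin{proof}
Consider a $2$-fan $(o,y_0,y_1,y_2)$, where $o$ has component $A$ and the $y_i$ are vertices of $A$. If some $[y_i,y_j]$ is not a piece, cut at $o,y_i,y_j$. Then all three chains determine $A$. Otherwise the three geodesics have a common vertex by Lemma \ref{lem:cycle}. If we cut at $y_0,y_1,y_2$, all three chains determine that vertex. In both cases the fan reduces to $\cC_0$.
\end{proof}

Two components are \emph{near} if some piece, possibly of length zero, joins them. Otherwise they are \emph{far}. By Corollary \ref{cor:geometry}(b), a geodesic between near components contains a piece joining them. If the components of two flags are far and both meet $A$, then the gap of the geodesic between the base points lies in $A$ and is not a piece. So \emph{these two flags determine $A$}.

\begin{Lemma}\label{lem:near}
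Suppose that three flags of a polygon have pairwise near components $B_1,B_2,B_3$. Then the polygon reduces to $\cC_2$. If the $B_i$ are pairwise disjoint, it reduces to $\cC_1$.
\end{Lemma}

\begin{proof}
Cut at these flags. The chain between the $i$-th and the $j$-th determines the vertices of a piece $\beta_{ij}$ joining $B_i$ to $B_j$. By Lemma \ref{lem:cycle}(i), these pieces can be connected by paths in the $B_i$ to form a closed path which lifts to $\widetilde X$. Let $T_i$ be the subtree traced by the lift of the path in $B_i$. The lift of $\beta_{ij}$ joins $T_i$ to $T_j$. We use the same names for vertices of $\widetilde X$ and their images.

If some $T_i$ meets the other two, take the triple $(B_1,B_2,B_3)$. If exactly one pair meets, number the trees so that $T_1$ meets $T_3$, and the vertex $w$ of $T_1\cup T_3$ nearest to $T_2$ lies in $T_1$. Then $w\in\beta_{12}\cap\beta_{23}$, and we take $(B_1,w,B_3)$.

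Suppose that the $T_i$ are pairwise disjoint, and let $w_{ij}$ be the vertex of $T_i$ nearest to $T_j$. If $w_{ij}=w_{ik}$ for every $i$, the median $m$ of these three vertices lies on all three pieces, and we take $(m,m,m)$. Otherwise, say $w_{12}\ne w_{13}$. Both vertices then lie on $\beta_{23}$, and we take $(B_1,w_{12},w_{13})$. These last two triples belong to $\cC_1$.
\end{proof}

\begin{Proposition}\label{prop:C2}
$\cC_2$ is small.
\end{Proposition}

\begin{proof}
Consider an $n$-fan $(o,v_0,\dots,v_n)$ in which the component of every $v_i$ meets the component $A$ of $o$. Colour each pair $\{v_i,v_j\}$ according as its components are equal, far, disjoint and near, or distinct and intersecting. By Ramsey's theorem we can fix an even absolute constant $n$ such that there are always nine flags all of whose pairs have the same colour. Call them $(y_i,B_i)$, $i\in\mathbb Z/9$, in cyclic order. We show that the fan reduces to $\cC_0\cup\cC_1$, which is small.

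For the first two colours, cut at any three of the nine flags. All three chains determine $B_1$ in the first case, and $A$ in the second. For the third colour use Lemma \ref{lem:near}.

Suppose that the $B_i$ are distinct and pairwise intersecting. By Corollary \ref{cor:geometry} they have a common vertex $m$, and there are vertices $t_i\in[y_i,y_{i+1}]\cap B_i\cap B_{i+1}$. Each $[m,t_i]$ is a piece. Lift these pieces to $\widetilde X$, starting at one lift of $m$, and let $\tilde t_i$ be their endpoints. By Corollary \ref{cor:geometry}(a), the segment from $\tilde t_i$ to $\tilde t_j$ projects onto $[t_i,t_j]$. For $i\ne j$ let $Z_{ij}$ be the subtree spanned by $\tilde t_i,\tilde t_{i+1},\dots,\tilde t_{j-1}$. The chain running forwards from $(y_i,B_i)$ to $(y_j,B_j)$ determines the images of all vertices of $Z_{ij}$.

Call $\{i,j\}$ \emph{separating} if $Z_{ij}\cap Z_{ji}=\emptyset$. If $i,j,k,l$ are in cyclic order, then $\{i,k\}$ and $\{j,l\}$ are not both separating. Indeed, otherwise both pairs of opposite sides of the quadrangle $\tilde t_i\tilde t_j\tilde t_k\tilde t_l$ would be disjoint, which is impossible in a tree. Since the Ramsey number $R(3,4)$ equals $9$, there are $i,j,k$ in cyclic order, no two of which form a separating pair. Cut the fan at these three flags.

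The union of $Z_{ij},Z_{jk},Z_{ki}$ is connected, since otherwise an edge would separate one of them from the other two, giving a separating pair. So one of them, say $Z_{ki}$, meets the other two. If $Z_{ij}$ also meets $Z_{jk}$, the three subtrees have a common vertex, and the fan reduces to $\cC_0$. If not, let $w\in Z_{ij}$ and $w'\in Z_{jk}$ be the ends of the shortest path between them. This path lies in $Z_{ki}$. It also lies in the segment from $\tilde t_{j-1}$ to $\tilde t_j$, which projects into $B_j$. So the images of $w$ and $w'$, together with $B_j$, give a reduction to $\cC_1$.
\end{proof}

\begin{Proposition}\label{prop:C3}
$\cC_3$ is small.
\end{Proposition}

\begin{proof}
Consider a triangle whose three components meet $A$. If no pair is far, it reduces to $\cC_2$ by Lemma \ref{lem:near}. If two pairs are far, both determine $A$. Using $A$ at their common vertex and the given components at the other two, we again reduce to $\cC_2$.

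There remain the triangles with components $B,B_0,B_1$, where $B$ is near to $B_0$ and $B_1$, and these two are far. If $B$ meets both, the triple is in $\cC_2$. Suppose that $B$ meets $B_0$ but not $B_1$. The bridge $e$ from $B$ to $B_1$ is a piece, and it lies in $A$. Let $w\in B$ be its initial vertex, and choose $z\in A\cap B\cap B_0$ by Corollary \ref{cor:geometry}(c). Then $[z,w]\subset A\cap B$ is a piece and $[z,w]e$ is reduced. Also $w\notin B_0\cup B_1$, as these components are far. So $w$ lies on the bridge between $B_0$ and $B_1$. By Corollary \ref{cor:geometry}(b), this bridge has length at most $d(B_0,w)+|e|\le3r$. Thus the triple $(B,B_0,w)$ gives a reduction to $\cC_2$.

Finally, consider the triangles in which $B$ is disjoint from $B_0$ and $B_1$. Take a $2$-fan $(o,v_0,v_1,v_2)$ of these, with components $B,B_0,B_1,B_2$. Let $A$ meet $B,B_0,B_1$ and let $A^*$ meet $B,B_1,B_2$. Cut at $v_0,v_1,v_2$, and let $I$ be the chain $(v_2,o,v_0)$. The other two chains determine $A$ and $A^*$ respectively. If $A=A^*$, use the triple $(B_0,A,B_2)\in\cC_2$.

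Assume $A\ne A^*$. Let $e_i$ be the bridge from $B$ to $B_i$, running from $w_i$ to $u_i$. These are pieces, with $e_0,e_1\subset A$ and $e_1,e_2\subset A^*$. The geodesics $[w_0,w_1]\subset A\cap B$ and $[w_1,w_2]\subset A^*\cap B$ are also pieces. By Corollary \ref{cor:geometry}(a), $[u_0,u_1]$ and $[u_1,u_2]$ are the reduced forms of $\overline{e_0}[w_0,w_1]e_1$ and $\overline{e_1}[w_1,w_2]e_2$, and their concatenation is homotopic to $\overline{e_0}[w_0,w_2]e_2$. Let $c$ be the vertex where these two geodesics, followed from $u_1$, part. It lies on the reduced form of the concatenation, hence on $\overline{e_0}[w_0,w_2]e_2$. So $I$ determines $u_0,u_2$ and $c$.

The path $[c,u_1]\subset A\cap A^*$ is a piece. If $[u_0,c]$ is not a piece, then $I$ determines $A$, and we put $C_0=A$. If it is a piece, then $c$ lies on the bridge between the far components $B_0,B_1$, by Corollary \ref{cor:geometry}(d). We then put $C_0=c$. In both cases the two chains at $v_0$ determine $C_0$. Define $C_2\in\{A^*,c\}$ symmetrically. Use the triple $(c,c,c)$ if $C_0=C_2=c$, and $(C_0,B_1,C_2)$ otherwise. It belongs to $\cC_2$, so Lemma \ref{lem:small} applies.
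\end{proof}

\subsection{Arbitrary triangles}

We return to the notation of Section \ref{sec:apriori}. In forms IV and V, call the side $ij$ \emph{short at $i$} if $\sigma_{ij}$ is a piece. If it is not short at $i$, it determines $A_i$. By \eqref{eq:star}, at most one side is short at each vertex. Call a triangle \emph{cyclic} if it has a diagram of form V in which, after renumbering, the side $12$ is short at $1$, the side $23$ at $2$, and the side $31$ at $3$.

\begin{Lemma}\label{lem:noncyclic}
A triangle which is not cyclic reduces to $\cC_3$.
\end{Lemma}

\begin{proof}
This is clear if the three geodesics have a common vertex. If the core is a single face, use $(B_1,B_2,B_3)$.

\vspace{.5em}
\noindent\textbf{Case 1.} The diagram has form IV. By \eqref{eq:star}, the side $ij$ determines $A_{ij}$. If no side is short anywhere, then each side determines $m$, by Lemma \ref{lem:face} applied to its face $\Pi_{ij}$, and we are done.

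Suppose that the side $ij$ is short at $i$. We claim that the side $ik$ also determines $A_{ij}$. It determines $B_i$, $A_{ik}$ and the ends of $\sigma_{ik}$. By Lemma \ref{lem:face} applied to $\Pi_i$, it determines $u_{ij}$ and $n_i$ after two more operations. The fourth operation gives $m$, since $n_imn_ku_{ki}$ is the only geodesic between its ends. The geodesic $u_{ij}n_im$ is not a piece, by \eqref{eq:star} for $\Pi_{ij}$. So the fifth operation gives $A_{ij}$, as claimed.

Put $C_i=A_{ij}$ if the side $ij$ is short at $i$, and $C_i=A_i$ if no side is short at $i$. We may assume that some side is short at $1$. Then $C_1,C_2,C_3$ all meet $A_{23}$.

\vspace{.5em}
\noindent\textbf{Case 2.} The diagram has form V. As the triangle is not cyclic, some side, say $12$, is short at neither end. So it determines $A_1$ and $A_2$. Let $\{i,j\}=\{1,2\}$. If the side $i3$ is not short at $i$, put $C_i=A_i$. If it is short at $i$, apply Lemma \ref{lem:face} to $\Pi_i$ and the components $B_i,A_j$. It shows that the side $12$ determines $t_{i3}$, and we put $C_i=t_{i3}$. Then $C_1,C_2$ and $C_3=B_3$ all meet $A_3$.
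\end{proof}

\begin{Lemma}\label{lem:cyclic}
The cyclic triangles of diameter at most $r$ form a small family.
\end{Lemma}

\begin{proof}
Split them into classes according to the renumbering, and to the positions along $\gamma_{12}$ of $\sigma_{12}$, of $\sigma_{21}$, and of $\gamma_{12}\cap B_2$. There are at most $6(r+1)^6$ classes, so it suffices to show that each is small, with the same constants. Take two triangles of one class, with base points $x_1,x_2,x_3$ and $x_1,x_2,x_3^*$, which share the side $12$. We mark the objects of the second with a star, and name flags by their base points. Then
\[\sigma_{12}=\sigma_{12}^*,\qquad A_2=A_2^*,\qquad B_2=B_2^*.\]
We show that the $2$-fan $(x_1,x_3,x_2,x_3^*)$ reduces to $\cC_3$.

\vspace{.5em}
\noindent\textbf{Case 1.} $A_1=A_1^*$. Cut at $x_1,x_3,x_2$. The chain $(x_2,x_3^*,x_1)$ determines everything that the side $12$ does, including $A_2$. It also determines $A_1^*=A_1$, because $\sigma_{13}^*$ is not a piece. So the argument in Case 2 of Lemma \ref{lem:noncyclic} applies, with this chain in place of the side $12$.

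\vspace{.5em}
\noindent\textbf{Case 2.} $A_1\ne A_1^*$. Cut at $x_3,x_2,x_3^*$, and let $I$ be the chain $(x_3^*,x_1,x_3)$. We have $\sigma_{12}\subset A_1\cap A_1^*$. If $m$ were in $A_1^*$, the arc $mt_{12}$ followed by $\sigma_{12}$ would lie in $A_1\cap A_1^*$. It would be a single piece, contrary to \eqref{eq:star} for $\Pi_1$. So $m\notin A_1^*$. Corollary \ref{cor:geometry}(d), applied to $t_{31}mt_{12}$, now shows that $m$ lies on the bridge between the vertex $t_{31}$ and $A_1^*$. The chain $I$ determines both of these, so it determines $m$.

The arc $mt_{31}$ followed by $\sigma_{31}$ consists of two pieces, so it is the only geodesic from $m$ to its endpoint on $\gamma_{31}$. It is not a piece, by \eqref{eq:star} for $\Pi_3$. Hence $I$ determines $A_3$, and by symmetry $A_3^*$. The chain $(x_3,x_2)$ determines $A_3$ and $B_2$, and the chain $(x_2,x_3^*)$ determines $B_2$ and $A_3^*$. The three components $A_3,B_2,A_3^*$ all meet $A_2=A_2^*$, as required.
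\end{proof}

\begin{Proposition}\label{prop:uniform}
The group $G$ has RD with a polynomial depending only on $P$.
\end{Proposition}

\begin{proof}
By Proposition \ref{prop:C3} and Lemmas \ref{lem:small}, \ref{lem:noncyclic} and \ref{lem:cyclic}, the family of all triangles is small. That is, $\tau(r)\le Cr^C\tau(Cr)^{1-\varepsilon}$. Iterating $N$ times gives
\[\log\tau(r)\le\sum_{j=0}^{N-1}(1-\varepsilon)^j\log\big(C(C^jr)^C\big)+(1-\varepsilon)^N\log\tau(C^Nr).\]
By Proposition \ref{prop:apriori} the last term tends to zero as $N\to\infty$. Hence $\tau(r)\le C'r^D$, where $D=C/\varepsilon$ and $C'$ depend only on $P$.

Nonnegative functions on $G$ are kernels on the flags whose component is a single vertex. So $\|f*g\|_2\le\tau(2r)\|f\|_2\|g\|_2$ if both $f$ and $g$ are supported in the ball of radius $r$. For such $f$, put $h_1=f^**f$ and $h_{j+1}=h_j*h_j$. Then $\|h_1\|_2\le\tau(2r)\|f\|_2^2$ and $\|h_{j+1}\|_2\le\tau(2^{j+1}r)\|h_j\|_2^2$. Let $\lambda$ be the left regular representation. Since the canonical trace is faithful, the spectral theorem gives
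\[\|\lambda(f)\|=\lim_j\|h_j\|_2^{2^{-j}}\le\|f\|_2\prod_{j\ge1}\tau(2^jr)^{2^{-j}}\le C'(4r)^D\|f\|_2.\qedhere\]
\end{proof}

\subsection{Passing to the limit}\label{sec:end}

We now drop the standing assumptions of this section.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Embed a component $\Gamma_0$ so that a given vertex $y$ goes to the identity. Then $\Aut(\Gamma_0)$ becomes a subgroup of $G$, and $d(y,hy)$ is the word length of $h$. So RD for $G$ implies uniform RD.

Conversely, assume uniform RD with polynomial $P$. Choose simple cycles $O_1,O_2,\dots$ which carry all the labels of simple cycles of $\Gamma$. Let $\Gamma_n$ be the union of the $\Aut(\Gamma)$-translates of $O_1,\dots,O_n$. Automorphisms of $\Gamma$ restrict to $\Gamma_n$. So $\Gamma_n$ has finitely many orbits of vertices, its pieces are pieces of $\Gamma$, and it is $Gr'(\frac16)$-labelled.

Let $\Delta$ be a component of $\Gamma_n$, contained in the component $\Gamma_0$ of $\Gamma$. It contains a simple cycle, which is not a piece of $\Gamma$. Hence any automorphism of $\Delta$ agrees with an automorphism of $\Gamma$ on that cycle, and therefore on all of $\Delta$. Thus $\Aut(\Delta)$ is a subgroup of $\Aut(\Gamma_0)$. Distances in $\Delta$ are at least those in $\Gamma_0$, so $\Gamma_n$ satisfies the hypothesis with the same $P$.

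By Proposition \ref{prop:uniform}, all the groups $G_n=G(\Gamma_n)$ have RD with one polynomial, which depends only on $P$. The group $G$ is their direct limit, and $G_n\to G$ is injective on any given ball once $n$ is large. The RD inequality for a given pair $f,g$ involves only one ball, so it holds in $G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:universal}]
In the graphical case take $P=1$. A classical $C'(\frac16)$ presentation corresponds to a $Gr'(\frac16)$-labelled disjoint union of cycles. At most $2r+1$ automorphisms of a cycle move a given vertex by at most $r$, so we can take $P(r)=2r+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BC}]
An \emph{unconditional completion} of a group algebra is its completion in a submultiplicative norm for which $|f|\le|g|$ implies $\|f\|\le\|g\|$. Lafforgue \cite{Laf02} constructs an assembly map with values in the $K$-theory of each such completion. These maps are compatible with one another and with the Baum--Connes assembly map. We use three known facts.
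\begin{itemize}
\item[(1)] For a hyperbolic group, the assembly map of every unconditional completion is an isomorphism \cite{Laf02,MY}.
\item[(2)] For a direct limit $G$ of hyperbolic groups, with arbitrary connecting homomorphisms, the assembly map of $\ell^1(G)$ is an isomorphism \cite{BEL}.
\item[(3)] If $G$ has RD and $s$ is large, the space $H^s(G)$ of functions $f$ with $(1+|\cdot|)^sf\in\ell^2(G)$ is a Banach algebra, dense and closed under inversion in $C_r^*(G)$ \cite{Laf00}.
\end{itemize}
Let $\pi_n\colon G_n\to G$ be as in the proof of Theorem \ref{thm:main}. The components of $\Gamma_n$ are now finite, and there are finitely many up to isomorphism. So $G_n$ is hyperbolic \cite{Gru}. Let $\cB$ be the completion of $\mathbb CG$ in the norm $\|\lambda(|f|)\|$, and let $\cB_n$ be the completion of $\mathbb CG_n$ in the norm $\|\lambda(\pi_{n*}|f|)\|$. Here $\lambda$ is the regular representation of $G$. These completions are unconditional.

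The maps $\cB_n\to\cB_{n+1}$ and $\ell^1(G_n)\to\cB_n$ are contractive. For $f\in\mathbb CG_n$ and large $m$, the support of the image of $f$ in $\mathbb CG_m$ maps injectively to $G$. Hence $\cB=\varinjlim\cB_n$ and $\ell^1(G)=\varinjlim\ell^1(G_n)$ as Banach algebras. By (1), each map $\ell^1(G_n)\to\cB_n$ is an isomorphism in $K$-theory. By continuity of $K$-theory, so is $\ell^1(G)\to\cB$.

By Theorem \ref{thm:main}, $G$ has RD, so there are continuous maps $H^s(G)\to\cB\to C_r^*(G)$. By (3), $H^s(G)$ is dense and closed under inversion in both of the other algebras. The density theorem shows that $\cB\to C_r^*(G)$ is an isomorphism in $K$-theory. Together with (2), this proves the Baum--Connes conjecture for $G$.

Graphical $C'(\frac16)$ groups are torsion-free \cite{Gru}. For torsion-free groups, the absence of nontrivial idempotents is a standard consequence of the surjectivity of the assembly map.
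\end{proof}

\begin{Examples}
\textbf{1.} Take any sequence of finite connected graphs of bounded degree, with girth tending to infinity and diameter at most a constant times the girth. By \cite{Osa}, a subsequence has a graphical $C'(\frac16)$ labelling over a finite set. For every such labelling, the group has RD and satisfies the Baum--Connes conjecture. If the graphs are expanders, it has no coarse embedding in Hilbert space.

\vspace{.5em}
\noindent\textbf{2.} Uniformity is a real restriction even when all components are finite; compare Sapir's example in \cite{Sap}. Let $\Theta_m$ be a directed path with $m$ vertices and edges labelled $t$. At its $i$-th vertex attach a cycle labelled $\prod_{l=1}^{100}ab^{100(m^2+i)+l}$. Let $\Delta_m$ be the mod $2$ homology cover of the resulting graph, and let $\Gamma=\bigsqcup_m\Delta_m$. No piece contains a subword $(ab^Na)^{\pm1}$. So the pieces in $\Delta_m$ have length at most $1300m^2$, while its girth exceeds $10^4m^2$, and $\Gamma$ is $Gr'(\frac16)$-labelled. The graph $\Delta_m$ has diameter $O(m^3)$ and deck group $(\mathbb Z/2)^m$. The characteristic functions of these subgroups show that $G(\Gamma)$ does not have RD.

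\vspace{.5em}
\noindent\textbf{3.} The metric condition cannot be replaced by $C(p)$, however large $p\ge7$ is. Put $w_n=\prod_{l=1}^{p}cb^{pn+l}$ and consider
\[\langle a,b,c\mid a^{2^n}w_n,\ n\ge1\rangle.\]
A piece contains at most one letter $c^{\pm1}$, so this presentation satisfies $C(p)$. No relator is a proper power, so the group is torsion-free, and $a\ne1$ by Greendlinger's lemma. The $2^n$ elements $a^k$ with $0\le k<2^n$ have length $O(n^2)$. An amenable subgroup of a group with RD has polynomial growth in the induced length \cite{Jol}, so this group does not have RD.
\end{Examples}

\end{document}
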